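\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[DNLS, differentiation by parts and $H^{1/6}$]{Derivative nonlinear Schr\"odinger equation, differentiation by parts and unconditional uniqueness in $H^{1/6}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the derivative nonlinear Schr\"odinger equation, on the line and on the circle, are unconditionally unique in $H^{s}$ for all $s\geq\frac16$, with no restriction on their size. This was known for $s\geq\frac12$. The exponent is optimal: for $s<\frac16$ the nonlinearity has to be understood in the extended sense, and we show that uniqueness then fails. We also prove uniqueness at the scaling critical regularity $L^{2}$ among solutions that are uniformly locally in $L^{4}_{t,x}$. Differentiation by parts is used to show that every $H^{1/6}$ solution lies in $L^{4}_{t,x}$, and this integrability allows us to solve the Lax system along the solution.
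\end{abstract}

\maketitle

\section{introduction and main results}

This paper concerns the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}
\label{maineq}
\begin{cases} iu_{t}+u_{xx}+i(|u|^{2}u)_{x}=0 &,\ (t,x)\in(0,T)\times\M\\
u(0,x)=u_{0}(x) &,\ x\in\M
\end{cases}
\end{equation}
where $\M$ is the line $\R$ or the circle $\T=\R/2\pi\Z$ and $0<T<\infty$. We write $f(u)=|u|^{2}u$. The space $H^{s}(\M)$ embeds in $L^{3}(\M)$ exactly when $s\geq\frac16$. In this range (\ref{maineq}) makes sense for every $u\in L^{\infty}((0,T),H^{s})$, and one can ask whether $u_{0}$ determines $u$ in this whole space. This is the question of unconditional uniqueness, which goes back to \cite{Kato}.

Local wellposedness for $s\geq\frac12$, with uniqueness in an auxiliary space, was obtained in \cite{Ta} on $\R$ and in \cite{He} on $\T$. By complete integrability the flow of smooth solutions extends continuously to $H^{1/6}(\M)$ for mass below $4\pi$ (see \cite{KNV}) and to all of $L^{2}(\R)$ (see \cite{HKNV}). These results do not exclude further solutions which are not limits of smooth ones. Unconditional uniqueness was proved in \cite{Win} for $H^{1}(\R)$, and for $s>\frac12$ in \cite{MY} on the line and in \cite{K1} on the circle. The best previous result that we know of is uniqueness in $L^{\infty}((0,T),H^{1/2})$, due to Kishimoto \cite{K2}. Here we settle the remaining range $\frac16\leq s<\frac12$.

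Our starting point is the differentiation by parts technique of \cite{BIT} and \cite{GKO}, as it was used by Chaichenets, Hundertmark, Kunstmann and Pattakos \cite{CHKP} for the cubic NLS with continuous Fourier variable. There the nearly resonant interactions are estimated directly and the others are differentiated by parts. For a rough solution the resulting time derivatives are measured in a supremum norm in frequency, which is finite because $f(u)\in L^{1}$. The papers \cite{MY}, \cite{K1}, \cite{K2} iterate such a procedure on a gauged form of (\ref{maineq}). We apply it only once, and to the quantity $\int|u|^{4}dx$ instead of the equation. This shows that every $H^{1/6}$ solution belongs to $L^{4}_{t,x}$. With this information the Lax system of Kaup and Newell \cite{KN} can be solved along the solution, and two solutions can be compared through a function which is entire in the spectral parameter.

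We work with the following notions of solution. Functions on $\T$ are always identified with periodic functions on $\R$.

\begin{definition}
\label{def1}
A weak solution of (\ref{maineq}) is a function $u\in L^{\infty}((0,T),L^{2}(\M))$ which lies in $L^{3}((0,T)\times I)$ for every bounded interval $I$ and satisfies $u_{t}=iu_{xx}-f(u)_{x}$ in the sense of distributions.
\end{definition}
For a weak solution and a test function $\phi$ the map $t\mapsto\int u\phi\,dx$ is in $W^{1,1}(0,T)$. Hence $u$ has a representative which is weakly continuous from $[0,T]$ to $L^{2}(\M)$. We always use this representative, and its value at $t=0$ is the initial datum.

\begin{definition}
\label{def2}
We denote by $X_{T}$ the set of weak solutions such that
\begin{itemize}
\item $\displaystyle\sup_{y\in\R}\int_{0}^{T}\int_{y}^{y+1}|u|^{4}\,dx\,dt<\infty$, and
\item $\displaystyle\omega(\ell):=\sup_{t\in[0,T],\,y\in\R}\int_{y}^{y+\ell}|u(t,x)|^{2}\,dx\to0$ as $\ell\to0$.
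\end{itemize}
\end{definition}
The second condition is automatic for $u\in C([0,T],L^{2})$, by compactness, and for $u\in L^{\infty}((0,T),L^{3})$, by H\"older's inequality. The next notion is due to Christ \cite{Ch}.

\begin{definition}
\label{def3}
A sequence of Fourier cutoffs is a sequence of multipliers $T_{N}$ in the $x$ variable whose symbols are compactly supported, uniformly bounded and converge pointwise to $1$. We call $u\in C([0,T],L^{2}(\M))$ a weak solution in the extended sense if there is a distribution $\mathfrak f$ on $(0,T)\times\M$ such that $f(T_{N}u)\to\mathfrak f$ for every sequence of Fourier cutoffs, and $u_{t}=iu_{xx}-\mathfrak f_{x}$.
\end{definition}

Here is our main result.

\begin{theorem}
\label{th1}
Let $\M=\R$ or $\M=\T$ and $s\geq\frac16$. Two weak solutions of (\ref{maineq}) in $L^{\infty}((0,T),H^{s}(\M))$ with the same initial datum coincide.
\end{theorem}

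It will be deduced from a uniqueness theorem at the scaling critical regularity.

\begin{theorem}
\label{th2}
Two elements of $X_{T}$ with the same initial datum coincide. In particular, weak solutions are unique in $C([0,T],L^{2}(\M))\cap L^{4}((0,T)\times\M)$.
\end{theorem}

\begin{remark}
By \cite{HKNV}, if Schwartz data converge in $H^{s}(\R)$, $s\geq0$, then the solutions converge in $C([0,T],H^{s}(\R))$ for every $T$. By \cite{KNV} the same is true for smooth data on $\T$ if $\frac16\leq s<\frac12$ and the limit satisfies $\|u_{0}\|_{2}^{2}<4\pi$. For $s\geq\frac16$ the limits are weak solutions. Theorem \ref{th1} therefore shows that (\ref{maineq}) is unconditionally globally wellposed in $H^{s}(\R)$ for all $s\geq\frac16$, and in $H^{s}(\T)$, $\frac16\leq s<\frac12$, for mass below $4\pi$.
\end{remark}

\begin{remark}
It is also proved in \cite{HKNV} that, for $\chi\in C_{c}^{\infty}(\R)$, the local smoothing norm $\sup_{y}\int_{0}^{T}\|\chi(\cdot-y)u\|_{H^{1/2}}^{2}dt$ stays bounded along $L^{2}$ convergent sequences of Schwartz data. Since $\|g\|_{4}^{4}\lesssim\|g\|_{2}^{2}\|g\|_{H^{1/2}}^{2}$, the limits belong to $X_{T}$. By Theorem \ref{th2} every $u_{0}\in L^{2}(\R)$ thus has exactly one solution in $X_{T}$. This describes the flow of \cite{HKNV} without reference to approximations. The results of \cite{KNV} and \cite{HKNV} are not used in the proofs of our theorems.
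\end{remark}

For $s\geq\frac16$ a solution in the extended sense which lies in $C([0,T],H^{s})$ is a weak solution, as one sees by taking smooth cutoffs. The last theorem shows that such solutions are unique if and only if $s\geq\frac16$.

\begin{theorem}
\label{th3}
Let $\M=\R$ or $\M=\T$. There is a nonzero weak solution in the extended sense of (\ref{maineq}) which belongs to $C([0,T],H^{s}(\M))$ for every $s<\frac16$ and has initial datum $0$.
\end{theorem}

\begin{remark}
Several ideas are borrowed. Comparing two spectral problems through an entire function and the Phragm\'en--Lindel\"of principle is classical in inverse spectral theory, see \cite{Be}. That the time part of a Lax system preserves Weyl solutions is well known for regular solutions, see \cite{Sa} and \cite{LY}. Integrability has been used for uniqueness of rough solutions of KdV type equations, by other methods, in \cite{CKV} and \cite{Ou}. Additional space-time bounds for arbitrary solutions also play a role in \cite{K2}, and our mollification argument is in the spirit of \cite{CET}. Theorem \ref{th3} adapts the scheme of \cite{Ch}, with concentrated building blocks as in \cite{GMPR} for the periodic generalised KdV equation and in \cite{Pe} for the periodic cubic NLS.
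\end{remark}

Section \ref{prel} collects notation and elementary estimates. In Section \ref{dbp} we differentiate by parts and obtain the $L^{4}$ bound. Section \ref{lax} solves the Lax system along a solution in $X_{T}$, and Section \ref{weyl} describes the result for large spectral parameter. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{uniq} and Theorem \ref{th3} in Section \ref{nonuniq}.

\section{Preliminaries}
\label{prel}

We write $\|\cdot\|_{p}$ for the norm of $L^{p}$, $\jb{\xi}=(1+|\xi|^{2})^{1/2}$ and $\hat g(\xi)=\int_{\M}e^{-ix\xi}g(x)\,dx$. Integrals over frequencies are taken with respect to Lebesgue measure on $\R$ if $\M=\R$ and counting measure on $\Z$ if $\M=\T$. For matrices $|\cdot|$ is the operator norm. A $2\times2$ matrix of determinant $1$ has the same norm as its inverse.

In this section and the next $K,L,N\in\{1,2,4,\ldots\}$. Let $w_{N}$ be the Fourier restriction of $w$ to $N/2<|\xi|\leq N$ for $N\geq2$, and to $|\xi|\leq1$ for $N=1$. The Littlewood--Paley inequality gives
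\begin{equation}
\label{LP}
\|w\|_{4}^{4}\lesssim\sum_{K\leq N}\int_{\M}|w_{K}|^{2}|w_{N}|^{2}\,dx.
\end{equation}
We denote by $S_{N}$ the multiplier with symbol $\varphi(\xi/N)$, where $\varphi\in C_{c}^{\infty}((-2,2))$, $0\leq\varphi\leq1$ and $\varphi=1$ on $[-1,1]$. These operators are uniformly bounded on every $L^{p}$ and converge strongly to the identity for $p<\infty$.

The set $\xi_{1}-\xi_{2}+\xi_{3}-\xi_{4}=0$ will be parametrised by
\begin{equation}
\label{param}
\xi_{1}=\xi+\alpha,\quad\xi_{2}=\xi,\quad\xi_{3}=\xi+\beta,\quad\xi_{4}=\xi+\alpha+\beta,
\end{equation}
so that $\xi_{1}^{2}-\xi_{2}^{2}+\xi_{3}^{2}-\xi_{4}^{2}=-2\alpha\beta$.

\begin{lemma}
\label{multi}
Let $k,l\geq0$ be even and $F_{1},\ldots,F_{4}\geq0$. Then
\begin{equation}
\label{four}
\int\big(k(\alpha)+k(\beta)\big)\prod_{j=1}^{4}F_{j}(\xi_{j})\,d\xi d\alpha d\beta\leq2\|k\|_{1}\prod_{j=1}^{4}\|F_{j}\|_{2}.
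\end{equation}
If $1\leq p,q\leq2$, $\frac1p+\frac1q=\frac32$ and $j_{0}\in\{1,2,3,4\}$, then
\begin{equation}
\label{three}
\int k(\alpha)l(\beta)\prod_{j\neq j_{0}}F_{j}(\xi_{j})\,d\xi d\alpha d\beta\leq\|k\|_{p}\|l\|_{q}\prod_{j\neq j_{0}}\|F_{j}\|_{2}.
\end{equation}
\end{lemma}
\begin{proof}
For (\ref{four}) we fix $\alpha$ and apply Cauchy--Schwarz to $F_{1}F_{2}$ and to $F_{3}F_{4}$, or we fix $\beta$ and apply it to $F_{2}F_{3}$ and to $F_{1}F_{4}$. For (\ref{three}) we use the frequency $\xi_{j}$ with $|j-j_{0}|=2$ as variable in place of $\xi$. The integral becomes $\int F_{j}\,(k*F')\,(l*F'')$, where $F'$ and $F''$ are the other two functions. Young's and H\"older's inequalities apply since $\frac12+(\frac1p-\frac12)+(\frac1q-\frac12)=1$.
\end{proof}

\begin{lemma}
\label{cubic}
We have $\sup_{\xi}\jb{\xi}^{\frac16}|\widehat{f(w)}(\xi)|\lesssim\|w\|_{H^{1/6}}\|w\|_{4}^{2}$.
\end{lemma}
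\begin{proof}
H\"older's inequality gives
\begin{equation}
\label{fdiff}
\|f(w)-f(\tilde w)\|_{1}\lesssim\|w-\tilde w\|_{2}\big(\|w\|_{4}^{2}+\|\tilde w\|_{4}^{2}\big).
\end{equation}
For $|\xi|\leq1$ take $\tilde w=0$. For $|\xi|>1$ take $\tilde w=w(\cdot+\pi/\xi)$. Then $\widehat{f(\tilde w)}(\xi)=-\widehat{f(w)}(\xi)$ and $\|w-\tilde w\|_{2}\lesssim|\xi|^{-1/6}\|w\|_{H^{1/6}}$.
\end{proof}

Finally, we need one fact from complex analysis.

\begin{lemma}
\label{PL}
Let $F$ be entire with $|F(\lambda)|\leq C\exp(C\jb{\lambda}^{8})$. If $F$ is bounded on each ray from the origin, with finitely many exceptions, then $F$ is constant.
\end{lemma}
\begin{proof}
Finitely many rays on which $F$ is bounded divide the plane into sectors of opening less than $\pi/8$. By the Phragm\'en--Lindel\"of principle $F$ is bounded in each sector, and Liouville's theorem applies.
\end{proof}

\section{differentiation by parts and the $L^{4}$ bound}
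\label{dbp}

We begin with an estimate for the linear equation, in which the forcing term is measured in a supremum norm in frequency.

\begin{lemma}
\label{linear}
Let $w\in C([0,T],L^{2})$ and $g\in L^{\infty}((0,T),L^{1})$ have spatial Fourier transforms supported in a fixed compact set, and suppose that $w_{t}=iw_{xx}-g_{x}$. Put
$$H=\sup_{t\in[0,T]}\|w(t)\|_{H^{1/6}},\qquad G(t)=\sup_{\xi}\jb{\xi}^{\frac16}|\hat g(t,\xi)|.$$
Then, with an absolute implicit constant,
$$\int_{0}^{T}\|w\|_{4}^{4}\,dt\lesssim(1+T)H^{4}+H^{3}\int_{0}^{T}G\,dt.$$
\end{lemma}
\begin{proof}
Let $c_{N}(t)=N^{1/6}\|w_{N}(t)\|_{2}$, so that $\sum_{N}c_{N}(t)^{2}\lesssim H^{2}$. The functions $v_{N}(t,\xi)=e^{it\xi^{2}}\widehat{w_{N}}(t,\xi)$ are Lipschitz in $t$ with values in $L^{2}$, and the equation gives
\begin{equation}
\label{vt}
\|\partial_{t}v_{N}(t)\|_{\infty}\lesssim N^{\frac56}G(t).
\end{equation}
Fix $K\leq N$. In the variables (\ref{param}) we have
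$$\int_{\M}|w_{K}|^{2}|w_{N}|^{2}dx=(2\pi)^{-3}\int e^{2it\alpha\beta}\,\Pi\,d\xi d\alpha d\beta,\qquad\Pi=v_{K}(\xi_{1})\overline{v_{K}(\xi_{2})}v_{N}(\xi_{3})\overline{v_{N}(\xi_{4})}.$$
We choose the threshold $A=(KN)^{1/3}$ and call $\mathcal A=\{|\alpha|>A,\ |\beta|>A\}$ the non-resonant set. Differentiating by parts on $\mathcal A$ we write the last integral as $\mathcal R+\partial_{t}\mathcal N_{0}-\mathcal N_{1}$, where
$$\mathcal R=\int_{\mathcal A^{c}}e^{2it\alpha\beta}\,\Pi,\qquad\mathcal N_{0}=\int_{\mathcal A}\frac{e^{2it\alpha\beta}}{2i\alpha\beta}\,\Pi,\qquad\mathcal N_{1}=\int_{\mathcal A}\frac{e^{2it\alpha\beta}}{2i\alpha\beta}\,\partial_{t}\Pi.$$
This is legitimate because all frequencies range over a compact set.

For the resonant part we use (\ref{four}) with $k=1_{[-A,A]}$ and get
$$|\mathcal R|\lesssim A\|w_{K}\|_{2}^{2}\|w_{N}\|_{2}^{2}=c_{K}^{2}c_{N}^{2}.$$
Since $2|\alpha\beta|^{-1}\leq\alpha^{-2}+\beta^{-2}$, the same inequality with $k(\alpha)=\alpha^{-2}1_{|\alpha|>A}$ gives $|\mathcal N_{0}|\lesssim c_{K}^{2}c_{N}^{2}$. After integration in time and summation over $K\leq N$ these two terms contribute $O((1+T)H^{4})$. By (\ref{LP}) it remains to prove that for almost every $t$
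\begin{equation}
\label{goal}
\sum_{K\leq N}|\mathcal N_{1}|\lesssim H^{3}G.
\end{equation}

Suppose that $|\alpha\beta|^{-1}\leq k(\alpha)l(\beta)$ on the part of $\mathcal A$ allowed by the supports of $v_{K}$ and $v_{N}$. We estimate the differentiated factor by (\ref{vt}) and the other three by (\ref{three}). This yields
\begin{equation}
\label{N1}
|\mathcal N_{1}|\lesssim G\,\|k\|_{p}\|l\|_{q}\Big(N^{\frac23}K^{-\frac13}c_{K}^{2}c_{N}+K^{\frac23}N^{-\frac13}c_{K}c_{N}^{2}\Big).
\end{equation}

If $N\leq4K$ we take $k(\alpha)=l(\alpha)=|\alpha|^{-1}1_{|\alpha|>A}$ and $p=q=\frac43$. Then $\|k\|_{p}\|l\|_{q}\lesssim A^{-1/2}\sim N^{-1/3}$. Hence $|\mathcal N_{1}|\lesssim GH(c_{K}^{2}+c_{N}^{2})$, and the sum over these pairs is $O(H^{3}G)$.

If $N\geq8K$ the supports force $|\alpha|\leq2K$ and $|\beta|\geq N/4$. In particular $\mathcal N_{1}=0$ unless $A<2K$, that is, unless $N<8K^{2}$. In that case we take
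$$k(\alpha)=|\alpha|^{-1}1_{A<|\alpha|\leq2K},\qquad l(\beta)=|\beta|^{-1}1_{|\beta|\geq N/4},\qquad p=1,\quad q=2.$$
We have $\|k\|_{1}\lesssim1+\log(2K/A)\lesssim(K/A)^{1/4}=(K^{2}/N)^{1/12}$ and $\|l\|_{2}\lesssim N^{-1/2}$. Thus (\ref{N1}) implies
$$|\mathcal N_{1}|\lesssim GH\Big[\Big(\frac{N}{K^{2}}\Big)^{\frac1{12}}c_{K}^{2}+\Big(\frac KN\Big)^{\frac56}c_{N}^{2}\Big].$$
We sum the first term over $N<8K^{2}$ for fixed $K$, and the second over $K\leq N$ for fixed $N$. Both sums are geometric, and (\ref{goal}) follows.
\end{proof}

For a smooth solution of (\ref{maineq}), Lemmata \ref{cubic} and \ref{linear} bound the fourth power of the $L^{4}_{t,x}$ norm in terms of its square. For a rough solution we do not know beforehand that this norm is finite, so we truncate in frequency.

\begin{proposition}
\label{L4}
Every weak solution $u\in L^{\infty}((0,T),H^{1/6}(\M))$ belongs to $L^{4}((0,T)\times\M)$.
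\end{proposition}
\begin{proof}
In this proof constants may depend on $T$ and on $\sup_{t}\|u(t)\|_{H^{1/6}}$. Let
$$Z_{N}=\|S_{N}u\|_{L^{4}((0,T)\times\M)}^{2},\qquad G_{N}(t)=\sup_{|\xi|\leq2N}\jb{\xi}^{\frac16}|\widehat{f(u)}(t,\xi)|.$$
Lemma \ref{linear} with $w=S_{N}u$ and $g=S_{N}f(u)$ gives
\begin{equation}
\label{ZG}
Z_{N}^{2}\lesssim1+\int_{0}^{T}G_{N}\,dt.
\end{equation}
Since $G_{N}\lesssim N^{1/6}\|u\|_{3}^{3}\lesssim N^{1/6}$, we obtain the preliminary bound
\begin{equation}
\label{crude}
Z_{N}\lesssim N^{\frac1{12}}.
\end{equation}
For each $t$ we have $S_{L}u\to u$ in $L^{3}$, and therefore
$$f(u)=f(S_{N}u)+\sum_{L\geq N}\big(f(S_{2L}u)-f(S_{L}u)\big)$$
in $L^{1}$. We apply Lemma \ref{cubic} to the first term. To the others we apply (\ref{fdiff}) together with $\|S_{2L}u-S_{L}u\|_{2}\lesssim L^{-1/6}$. The result is $G_{N}\lesssim\sum_{L\geq N}(N/L)^{1/6}\|S_{L}u\|_{4}^{2}$. By (\ref{ZG}) and Cauchy--Schwarz in time,
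\begin{equation}
\label{rec}
Z_{N}^{2}\lesssim1+\sum_{L\geq N}\Big(\frac NL\Big)^{\frac16}Z_{L}.
\end{equation}
Let $Y_{N}=\sup_{L\geq N}(N/L)^{1/12}Z_{L}$, which is finite by (\ref{crude}). For $K\geq N$ inequality (\ref{rec}) gives
$$Z_{K}^{2}\lesssim1+Y_{N}\sum_{L\geq K}\Big(\frac KL\Big)^{\frac16}\Big(\frac LN\Big)^{\frac1{12}}\lesssim1+\Big(\frac KN\Big)^{\frac1{12}}Y_{N}.$$
Multiplying by $(N/K)^{1/6}$ and taking the supremum over $K\geq N$ we find $Y_{N}^{2}\lesssim1+Y_{N}$. Hence $Z_{N}\leq Y_{N}\lesssim1$ uniformly in $N$, and Fatou's lemma completes the proof.
\end{proof}

\section{the Lax system along a weak solution}
\label{lax}

For $\lambda\in\C$ and a function $w$ we set
$$a=i\lambda^{2},\qquad\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q[w]=\begin{pmatrix}0&w\\\bar w&0\end{pmatrix},$$
and we write the Kaup--Newell pair in the form
\begin{equation}
\label{UV}
U[w]=a\sigma+\lambda Q[w],\qquad V[w]=(2ia-|w|^{2})U[w]+i\lambda\sigma Q[w_{x}].
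\end{equation}
Since $\sigma Q=-Q\sigma$ and $Q[w]^{2}=|w|^{2}\,\mathrm{Id}$, we have $[U,V]=2ia\lambda Q[w_{x}]-a(|w|^{2})_{x}\sigma$. Together with $i\sigma Q[w]=Q[iw]$ this gives the identity
\begin{equation}
\label{curv}
U_{t}-V_{x}+[U,V]=\lambda Q\big[w_{t}-iw_{xx}+f(w)_{x}\big].
\end{equation}

In this section and the next we fix $u\in X_{T}$, and constants may depend on $u$ and $T$. The matrix $V[u]$ is only a distribution, so we mollify. Let $u_{\epsilon}=\eta_{\epsilon}*u$, $0<\epsilon<1$, where $\eta_{\epsilon}\geq0$ is a standard mollifier in $x$ supported in $[-\epsilon,\epsilon]$. For every compact interval $I$ the function $u_{\epsilon}$ and all its $x$ derivatives lie in $W^{1,1}((0,T),C(I))$, and
$$\partial_{t}u_{\epsilon}-i\partial_{x}^{2}u_{\epsilon}+f(u_{\epsilon})_{x}=\partial_{x}e_{\epsilon},\qquad e_{\epsilon}=f(u_{\epsilon})-\eta_{\epsilon}*f(u).$$
By the first condition in Definition \ref{def2},
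\begin{equation}
\label{moll}
u_{\epsilon}\to u\ \mbox{ in }L^{4}((0,T)\times I),\qquad e_{\epsilon}\to0\ \mbox{ in }L^{\frac43}((0,T)\times I).
\end{equation}
Using Fubini's theorem we choose a point $x_{0}$ and a sequence $\epsilon\to0$ along which $e_{\epsilon}(\cdot,x_{0})\to0$ in $L^{1}(0,T)$. From now on $\epsilon$ belongs to this sequence.

Write $U_{\epsilon}=U[u_{\epsilon}]$ and $V_{\epsilon}=V[u_{\epsilon}]$, and define the matrix $\Psi_{\epsilon}(t,x,\lambda)$ by the linear differential equations
$$\Psi_{\epsilon}(0,x_{0})=\mathrm{Id},\qquad\partial_{t}\Psi_{\epsilon}(t,x_{0})=V_{\epsilon}(t,x_{0})\Psi_{\epsilon}(t,x_{0}),\qquad\partial_{x}\Psi_{\epsilon}=U_{\epsilon}\Psi_{\epsilon}.$$
It is entire in $\lambda$, absolutely continuous in $t$, and has determinant $1$. By Gronwall's inequality the transfer matrix $\mathcal T(x,y)=\Psi_{\epsilon}(t,x)\Psi_{\epsilon}(t,y)^{-1}$ satisfies
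\begin{equation}
\label{transf}
|\mathcal T(x,y)-\mathrm{Id}|\leq\exp\Big(|\lambda|^{2}|I|+|\lambda||I|^{\frac12}\|u_{\epsilon}(t)\|_{L^{2}(I)}\Big)-1,\qquad x,y\in I.
\end{equation}
The following lemma is the reason why we need the space $L^{4}_{t,x}$.

\begin{lemma}
\label{error}
We have $\partial_{t}\Psi_{\epsilon}=(V_{\epsilon}+R_{\epsilon})\Psi_{\epsilon}$, where $R_{\epsilon}\to0$ in $L^{1}((0,T)\times I)$ for every compact interval $I$, uniformly for $\lambda$ in bounded sets.
\end{lemma}
\begin{proof}
We drop the index $\epsilon$ and put $E=\lambda Q[e_{\epsilon}]$. The matrix $\Psi^{-1}(\Psi_{t}-V\Psi)$ vanishes at $x=x_{0}$. By (\ref{curv}) its $x$ derivative is
$$\Psi^{-1}E_{x}\Psi=(\Psi^{-1}E\Psi)_{x}+\Psi^{-1}[U,E]\Psi.$$
Integrating from $x_{0}$ to $x$ we obtain
$$R(x)=E(x)-\mathcal T(x,x_{0})E(x_{0})\mathcal T(x_{0},x)+\int_{x_{0}}^{x}\mathcal T(x,y)[U,E](y)\mathcal T(y,x)\,dy.$$
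We may assume that $x_{0}\in I$. For bounded $\lambda$ the transfer matrices are bounded uniformly in $t$ and $\epsilon$ by (\ref{transf}). Therefore
$$\int_{0}^{T}\int_{I}|R|\,dxdt\lesssim\int_{0}^{T}|e_{\epsilon}(t,x_{0})|\,dt+\int_{0}^{T}\int_{I}(1+|u_{\epsilon}|)|e_{\epsilon}|\,dxdt,$$
which tends to zero by the choice of $x_{0}$ and (\ref{moll}).
\end{proof}

\begin{proposition}
\label{prop}
Along a subsequence $\Psi_{\epsilon}$ converges locally uniformly on $[0,T]\times\R\times\C$. The limit $\Psi$ is continuous, entire in $\lambda$, has determinant $1$ and satisfies $\Psi_{x}=U[u(t)]\Psi$ for every $t$. Moreover, the matrix
$$P(t,x,\lambda)=\Psi(t,x,\lambda)\Psi(0,x,\lambda)^{-1}$$
obeys, with a constant $C$ independent of $t$, $x$ and $\lambda$,
\begin{equation}
\label{order}
|P(t,x,\lambda)|\leq2\exp(C\jb{\lambda}^{8}).
\end{equation}
\end{proposition}
\begin{proof}
Let $\Lambda\geq1$ and $|\lambda|\leq\Lambda$. Let $I$ be a compact interval of length at most $1$, $I'=I+[-1,1]$, and let $\chi$ be a smooth function supported in $I$. For a fixed vector $c\in\C^{2}$ put $\psi=\Psi_{\epsilon}c$ and $h(t)=\int\chi\psi\,dx$. We use Lemma \ref{error} and integrate by parts in the last term of $V_{\epsilon}$:
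$$h'=\int\Big(\chi(2ia-|u_{\epsilon}|^{2})U_{\epsilon}-i\lambda\sigma Q[u_{\epsilon}](\chi'+\chi U_{\epsilon})+\chi R_{\epsilon}\Big)\psi\,dx.$$
No derivative of $u_{\epsilon}$ is left, and hence
\begin{equation}
\label{hprime}
|h'(t)|\lesssim\|\chi\|_{C^{1}}\Big(\Lambda^{4}\big(1+\|u(t)\|_{L^{3}(I')}^{3}\big)+\|R_{\epsilon}(t)\|_{L^{1}(I)}\Big)\sup_{x\in I}|\psi(t,x)|.
\end{equation}

First take $|I|=c_{0}\Lambda^{-2}$, where $c_{0}$ depends only on $\sup_{t}\|u(t)\|_{2}$ and is so small that the right side of (\ref{transf}) is at most $\frac13$. Take $\chi\geq0$ with $\int\chi=1$ and $\|\chi\|_{C^{1}}\lesssim\Lambda^{4}$. Then $\frac23|\psi(t,x)|\leq|h(t)|\leq\frac43|\psi(t,x)|$ for all $x\in I$. By Definition \ref{def2} the integral $\int_{0}^{T}\|u\|_{L^{3}(I')}^{3}dt$ is bounded independently of the position of $I$. Gronwall's inequality and Lemma \ref{error} now give
\begin{equation}
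\label{gron}
|\Psi_{\epsilon}(t,x)c|\leq2\exp\big(C\Lambda^{8}+o(1)\big)|\Psi_{\epsilon}(0,x)c|,\qquad x\in I.
\end{equation}
Here $C$ is independent of $I$ and $\Lambda$, and $o(1)\to0$ as $\epsilon\to0$ for fixed $I$ and $\Lambda$. By (\ref{gron}) and (\ref{transf}) the sequence $\Psi_{\epsilon}$ is bounded on compact sets.

It is also equicontinuous on compact sets. In $\lambda$ this follows from Cauchy's estimates, and in $x$ from (\ref{transf}). For the variable $t$ we use (\ref{hprime}) and Lemma \ref{error} again. They show that, for every fixed $\chi$, the averages $\int\chi\Psi_{\epsilon}\,dx$ are equicontinuous in $t$. By the equicontinuity in $x$, such averages approximate $\Psi_{\epsilon}(t,x)$ uniformly in $t$ and $\epsilon$.

The Arzel\`a--Ascoli theorem provides the subsequence. For every $t$ we have $u_{\epsilon}(t)\to u(t)$ in $L^{2}$, so the equation in $x$ passes to the limit. Finally, (\ref{gron}) with $\Lambda=\jb{\lambda}$ gives (\ref{order}).
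\end{proof}

\section{Weyl solutions and large spectral parameter}
\label{weyl}

We call a ray $\{re^{i\vartheta}:r>0\}$ \textbf{admissible} if $\sin2\vartheta\neq0$. Only four rays are not admissible. In this section $\lambda$ lies on a fixed admissible ray, so that
$$\kappa:=|\re a|\sim|\lambda|^{2}.$$
Constants may depend on the ray but, unless indicated, not on $\lambda$, $t$ or $x$. Splitting $\R$ into intervals of length $1/\kappa$ and using Cauchy--Schwarz we see that
$$\delta(\lambda):=|\lambda|\sup_{t,x}\int_{\R}e^{-2\kappa|x-y|}|u(t,y)|\,dy\lesssim\omega(1/\kappa)^{\frac12},$$
which tends to zero as $|\lambda|\to\infty$ by Definition \ref{def2}. We only consider $\lambda$ so large that $\delta\leq\frac18$.

The operators $(\partial_{x}\pm2a)^{-1}$ are convolutions with kernels which are supported on a half line and have modulus $e^{-2\kappa|x|}$ there. For fixed $t$ consider the equations
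\begin{equation}
\label{ricc}
m=\lambda(\partial_{x}+2a)^{-1}(\bar u-um^{2}),\qquad n=\lambda(\partial_{x}-2a)^{-1}(u-\bar un^{2}).
\end{equation}
On the unit ball of $C_{b}(\R)$ the right sides have norm and Lipschitz constant at most $2\delta$. Hence there are unique solutions $m$ and $n$ in this ball. They satisfy $|m|,|n|\leq2\delta\leq\frac14$, depend only on $u(t)$ and $\lambda$, and are periodic if $u$ is. We put
$$\rho=\lambda um,\qquad W=\begin{pmatrix}1&n\\m&1\end{pmatrix},$$
and note that $W$ and $W^{-1}$ are bounded by an absolute constant. By (\ref{ricc}) the functions
$$\psi^{+}=\begin{pmatrix}1\\m\end{pmatrix}\exp\Big(ax+\int_{0}^{x}\lambda um\,dy\Big),\qquad\psi^{-}=\begin{pmatrix}n\\1\end{pmatrix}\exp\Big(-ax+\int_{0}^{x}\lambda\bar un\,dy\Big)$$
are linearly independent solutions of $\psi_{x}=U[u(t)]\psi$.

\begin{lemma}
\label{weyllem}
The following hold for every $t\in[0,T]$.
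\begin{itemize}
\item[(i)] A solution of $\psi_{x}=U[u(t)]\psi$ tends to zero as $x\re a\to\mp\infty$ if and only if it is a multiple of $\psi^{\pm}$.
\item[(ii)] $\|\rho\|_{1}\lesssim\|u\|_{2}^{2}$ and $\|\rho\|_{2}\lesssim\|u\|_{4}^{2}$.
\item[(iii)] $2i\int_{\M}\rho\,dx\to\|u\|_{2}^{2}$ as $|\lambda|\to\infty$ along the ray.
\end{itemize}
\end{lemma}
\begin{proof}
The integral of $|\lambda u|$ over an interval of length $1/\kappa$ is at most $e\delta$. Since $2e\delta^{2}<\frac12$, the integrals in the definition of $\psi^{\pm}$ are at most $\frac12(1+\kappa|x|)$ in modulus. Thus $\psi^{\pm}\to0$ and $|\psi^{\mp}|\to\infty$ as $x\re a\to\mp\infty$, which proves (i).

By (\ref{ricc}) and Young's inequality $\|m\|_{p}\lesssim|\lambda|\kappa^{-1}\|u\|_{p}\lesssim|\lambda|^{-1}\|u\|_{p}$. Taking $p=2$ and $p=4$ we obtain (ii).

For (iii) we write $2i\rho=u\,\mathcal K(\bar u-um^{2})$, where $\mathcal K=2a(\partial_{x}+2a)^{-1}$. The symbol $2a/(i\xi+2a)$ is bounded by $|a|/\kappa\lesssim1$ and tends to $1$ pointwise. So $\mathcal K\bar u\to\bar u$ in $L^{2}$, while $\|\mathcal K(um^{2})\|_{2}\lesssim\delta^{2}\|u\|_{2}\to0$.
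\end{proof}

The next lemma says that $P$ is diagonal with respect to these solutions, and computes the first diagonal entry.

\begin{lemma}
\label{flux}
There are nonvanishing functions $\mu_{\pm}(t,x)$ such that
\begin{equation}
\label{diag}
P(t,x)=W(t,x)\,\diag(\mu_{+},\mu_{-})\,W(0,x)^{-1}.
\end{equation}
Moreover $\mu_{+}=e^{\theta}$, where $\theta$ is continuous, $\theta(0,x)=0$ and
\begin{equation}
\label{thetax}
\theta_{x}(t,x)=\rho(t,x)-\rho(0,x).
\end{equation}
For every $\chi\in C_{c}^{\infty}(\R)$ we have
\begin{equation}
\label{thetat}
\int_{\R}\chi\,\theta(t)\,dx=\int_{0}^{t}\int_{\R}\Big[\chi\big(2ia^{2}-2a|u|^{2}+4ia\rho+i\rho^{2}-|u|^{2}\rho\big)-i\chi'\rho\Big]dx\,d\tau.
\end{equation}
\end{lemma}
\begin{proof}
There is a vector $c\neq0$ with $\psi^{+}(0,x)=\Psi(0,x)c$. The function
$$\psi(t,x):=\Psi(t,x)c=P(t,x)\psi^{+}(0,x)$$
is a nonzero solution of $\psi_{x}=U[u(t)]\psi$. Since (\ref{order}) is uniform in $x$, it tends to zero as $x\re a\to-\infty$. By Lemma \ref{weyllem} it is a multiple of $\psi^{+}(t,\cdot)$. The same argument applies to $\psi^{-}$, and (\ref{diag}) follows with $\mu_{+}=\psi_{1}(t,x)/\psi_{1}(0,x)$. This function is continuous, never zero, and equal to $1$ at $t=0$. We let $\theta$ be its continuous logarithm vanishing at $t=0$. Then (\ref{thetax}) follows from the formula for $\psi^{+}$.

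To prove (\ref{thetat}), let $I$ be a compact interval containing the support of $\chi$, and let $\psi_{\epsilon}=\Psi_{\epsilon}c$. By Proposition \ref{prop}, for small $\epsilon$ the component $\psi_{\epsilon,1}$ stays away from zero on $[0,T]\times I$, and $m_{\epsilon}:=\psi_{\epsilon,2}/\psi_{\epsilon,1}\to m$ uniformly there. Likewise the continuous logarithms $\theta_{\epsilon}$ of $\psi_{\epsilon,1}(t,x)/\psi_{\epsilon,1}(0,x)$, vanishing at $t=0$, converge uniformly to $\theta$. With $\rho_{\epsilon}=\lambda u_{\epsilon}m_{\epsilon}$, Lemma \ref{error} and (\ref{UV}) give
$$\partial_{t}\theta_{\epsilon}=(2ia-|u_{\epsilon}|^{2})(a+\rho_{\epsilon})+i\lambda m_{\epsilon}\partial_{x}u_{\epsilon}+O(|R_{\epsilon}|).$$
The equation in $x$ implies $\partial_{x}m_{\epsilon}=\lambda\bar u_{\epsilon}-2am_{\epsilon}-\lambda u_{\epsilon}m_{\epsilon}^{2}$. Hence
$$i\lambda m_{\epsilon}\partial_{x}u_{\epsilon}=i\partial_{x}\rho_{\epsilon}-a|u_{\epsilon}|^{2}+2ia\rho_{\epsilon}+i\rho_{\epsilon}^{2}.$$
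Therefore (\ref{thetat}) holds for $\theta_{\epsilon},u_{\epsilon},\rho_{\epsilon}$, up to an error which tends to zero by Lemma \ref{error}. The integrand is a polynomial in $m_{\epsilon},u_{\epsilon},\bar u_{\epsilon}$ of degree at most three in $(u_{\epsilon},\bar u_{\epsilon})$. By (\ref{moll}) we may pass to the limit.
\end{proof}

We can now show that, up to bounded factors, $\mu_{\pm}$ are determined by the initial datum.

\begin{proposition}
\label{asym}
There is a number $\Omega(\lambda)$, depending only on $\lambda$ and $u_{0}$, such that
$$|\mu_{\pm}(t,x)|\sim e^{\pm t\re\Omega(\lambda)}$$
for all $t\in[0,T]$, $x\in\R$ and all large $\lambda$ on the ray.
\end{proposition}
\begin{proof}
Taking determinants in (\ref{diag}) we see that $|\mu_{+}\mu_{-}|\sim1$. So it is enough to show that
\begin{equation}
\label{theta}
\theta(t,x)=t\,\Omega(\lambda)+O(1).
\end{equation}
By (\ref{thetax}) and Lemma \ref{weyllem}(ii),
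\begin{equation}
\label{var}
\|\theta_{x}(t)\|_{L^{1}(\M)}\lesssim1.
\end{equation}

Let $\M=\R$. Fix $\lambda$ and a function $\chi\in C_{c}^{\infty}((0,1))$ with $\chi\geq0$ and $\int\chi=1$, and apply (\ref{thetat}) to $\chi(\cdot-y)$. Since $|\rho|\leq|\lambda||u|$ we get
$$\Big|\int_{\R}\chi(x-y)\theta(t,x)\,dx-2ia^{2}t\Big|\leq C_{\lambda}\int_{0}^{T}\int_{y}^{y+1}\big(|u|+|u|^{3}\big)\,dx\,d\tau.$$
As $y\to\infty$ the $L^{2}$ norm of $u$ on $(0,T)\times(y,y+1)$ tends to zero and its $L^{4}$ norm stays bounded. Thus the right side tends to zero. Together with (\ref{var}) this proves (\ref{theta}) with $\Omega=2ia^{2}$.

Let $\M=\T$. Choose $\chi\in C_{c}^{\infty}(\R)$ with $\chi\geq0$ and $\sum_{k\in\Z}\chi(x+2\pi k)=1$, so that $\int\chi=2\pi$. Then (\ref{thetat}) becomes
\begin{equation}
\label{torus}
\int_{\R}\chi\,\theta(t)\,dx=\int_{0}^{t}\int_{\T}\big(2ia^{2}-2a|u|^{2}+4ia\rho+i\rho^{2}-|u|^{2}\rho\big)\,dx\,d\tau.
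\end{equation}
If we replace $\chi$ by $\chi(\cdot-2\pi)$ the right side does not change, while by (\ref{thetax}) the left side changes by $2\pi\int_{\T}(\rho(t)-\rho(0))\,dx$. Hence $\int_{\T}\rho\,dx$ is conserved, for all large $\lambda$. By Lemma \ref{weyllem}(iii) the mass $\|u(t)\|_{2}^{2}$ is conserved as well. By Lemma \ref{weyllem}(ii) the last two terms in (\ref{torus}) contribute $O(\int_{0}^{T}\|u\|_{4}^{4}\,d\tau)=O(1)$. Using (\ref{var}) we arrive at (\ref{theta}) with
$$\Omega=2ia^{2}+\frac1{2\pi}\int_{\T}\big(4ia\rho(0,x)-2a|u_{0}(x)|^{2}\big)\,dx,$$
and the proof is finished.
\end{proof}

\section{unconditional uniqueness}
\label{uniq}

Let $u,v\in X_{T}$ have the same initial datum. We mark the objects of the last two sections with a superscript $u$ or $v$.

\begin{lemma}
\label{phase}
There is a continuous function $\gamma:[0,T]\to\C\setminus\{0\}$ with $\gamma(0)=1$ such that $u(t)=\gamma(t)v(t)$ for all $t$, and $|\gamma(t)|=1$ whenever $v(t)\neq0$.
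\end{lemma}
\begin{proof}
Consider
$$\mathcal C(t,x,\lambda)=P^{u}(t,x,\lambda)\,P^{v}(t,x,\lambda)^{-1}.$$
By Proposition \ref{prop} this matrix is continuous, entire in $\lambda$, of determinant $1$, and bounded by $4\exp(C\jb{\lambda}^{8})$. Let $\lambda$ be large on an admissible ray. Since $W^{u}(0,x)=W^{v}(0,x)$, formula (\ref{diag}) gives
$$\mathcal C=W^{u}(t,x)\,\diag\Big(\frac{\mu_{+}^{u}}{\mu_{+}^{v}},\frac{\mu_{-}^{u}}{\mu_{-}^{v}}\Big)\,W^{v}(t,x)^{-1}.$$
The number $\Omega(\lambda)$ in Proposition \ref{asym} is the same for $u$ and $v$. Hence $\mathcal C$ is bounded on every admissible ray, and by Lemma \ref{PL} it does not depend on $\lambda$.

We have $P^{u}_{x}=U[u(t)]P^{u}-P^{u}U[u_{0}]$, and similarly for $v$. Therefore
$$\mathcal C_{x}=U[u(t)]\,\mathcal C-\mathcal C\,U[v(t)]=i\lambda^{2}[\sigma,\mathcal C]+\lambda\big(Q[u(t)]\,\mathcal C-\mathcal C\,Q[v(t)]\big)$$
for every $t$ and $\lambda$, in the sense of distributions in $x$. We compare the powers of $\lambda$. The powers $\lambda^{0}$ and $\lambda^{2}$ show that $\mathcal C$ is independent of $x$ and diagonal. So $\mathcal C=\diag(d(t),d(t)^{-1})$ with $d$ continuous and $d(0)=1$. The power $\lambda^{1}$ gives $u=d^{2}v$ and $\bar u=d^{-2}\bar v$. The lemma follows with $\gamma=d^{2}$.
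\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By weak continuity the set $J=\{t:v(t)\neq0\}$ is relatively open in $[0,T]$. If $v(t_{1})=0$ for some $t_{1}<T$, then Lemma \ref{phase}, applied on $[t_{1},T]$ to $v$ and the zero solution, shows that $v$ vanishes on $[t_{1},T]$. Hence $J$ is empty or an interval containing $0$. Outside $J$ we have $u=\gamma v=0=v$.

Let $t_{0}\in J$ and choose a test function $\phi$ with $\int v(t_{0})\phi\,dx\neq0$. Near $t_{0}$ the function $\gamma=\int u\phi\,dx/\int v\phi\,dx$ is absolutely continuous. Since $|\gamma|=1$ there, we have $f(u)=\gamma f(v)$, and the equation gives
$$\frac{d}{dt}\int u\phi\,dx=\int\big(iu\phi''+f(u)\phi'\big)\,dx=\gamma\,\frac{d}{dt}\int v\phi\,dx.$$
Thus $\gamma'=0$ near $t_{0}$. We conclude that $\gamma=1$ on $J$, that is, $u=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
It suffices to treat $s=\frac16$. A weak solution in $L^{\infty}((0,T),H^{1/6})$ satisfies the first condition of Definition \ref{def2} by Proposition \ref{L4}. It satisfies the second because $\omega(\ell)\leq\ell^{1/3}\sup_{t}\|u(t)\|_{3}^{2}$ for $\ell\leq1$. So it lies in $X_{T}$, and Theorem \ref{th2} applies.
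\end{proof}

\section{nonuniqueness in the extended sense below $H^{1/6}$}
\label{nonuniq}

Let $\mathcal D=C_{c}^{\infty}((0,T]\times\M)$. We call a pair $(u,F)\in\mathcal D\times\mathcal D$ an \textbf{approximate solution} if
$$u_{t}-iu_{xx}+f(u)_{x}=F_{x}.$$
For $g\in\mathcal D$ and nonnegative functions $h_{1},h_{2},h_{3}$ of the frequency we define
$$g^{*}(\xi)=\sup_{t}|\hat g(t,\xi)|,\qquad[g]=\int\jb{\xi}^{-2}g^{*}(\xi)\,d\xi,$$
$$B(h_{1},h_{2},h_{3})=\int\jb{\xi_{1}-\xi_{2}+\xi_{3}}^{-2}h_{1}(\xi_{1})h_{2}(\xi_{2})h_{3}(\xi_{3})\,d\xi_{1}d\xi_{2}d\xi_{3},$$
and $B(h)=B(h,h,h)$. Each $g^{*}$ is rapidly decreasing, and
\begin{equation}
\label{B}
[g_{1}\bar g_{2}g_{3}]\lesssim B(g_{1}^{*},g_{2}^{*},g_{3}^{*}),\qquad B(h_{1},h_{2},h_{3})\lesssim\|h_{i}\|_{1}\|h_{j}\|_{2}\|h_{k}\|_{2}
\end{equation}
whenever $\{i,j,k\}=\{1,2,3\}$. The iteration step is contained in the next lemma.

\begin{lemma}
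\label{step}
Let $(u,F)$ be an approximate solution, $0\leq h\in L^{1}\cap L^{2}$, $0\leq s<\frac16$ and $\epsilon>0$. There is an approximate solution $(u+w,\tilde F)$ such that
$$\|\jb{\xi}^{s}w^{*}\|_{2}\leq\epsilon,\qquad[\tilde F]\leq\epsilon,\qquad B(h+w^{*})\leq B(h)+C_{0}[F]+\epsilon,$$
where $C_{0}$ is an absolute constant.
\end{lemma}
\begin{proof}
Choose a real $\zeta\in\mathcal D$ which equals $1$ on the support of $F$ and for which $\int\jb{\xi}^{2}\zeta^{*}d\xi$ is bounded by an absolute constant. On $\T$ we take a cutoff in time, and on $\R$ we multiply it by a wide dilate of a fixed cutoff in space. For integers $L\geq1$ and $K\geq2$ let
$$D(x)=K^{-\frac23}\sum_{l=1}^{K}e^{iLlx},\qquad\mbox{so that}\qquad f(D)=\sum_{|l|\leq2K}d_{l}\,e^{iLlx}$$
with $0\leq d_{l}\leq1$ and $d_{0}=\frac{K-1}{2K}\geq\frac14$. Fix $\phi\in C_{c}^{\infty}(\M)$ with $\int\phi=1$, put $b_{2}=b_{5}=\zeta$ and $b_{3}=-F/(2d_{0})$, and define
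$$z=D\sum_{\nu\in\{2,3,5\}}b_{\nu}\,e^{5i\nu KLx},\qquad r=-\phi\int_{\M}z\,dx,\qquad w=z+r.$$
Since $\int w\,dx=0$, the function $w_{t}$ has a primitive $\partial_{x}^{-1}w_{t}\in\mathcal D$, which we take of mean zero on $\T$. Thus $(u+w,\tilde F)$ is an approximate solution with
\begin{equation}
\label{Ftilde}
\tilde F=\big(F+f(z)\big)+\big(f(u+z+r)-f(u)-f(z)\big)+\big(\partial_{x}^{-1}w_{t}-iw_{x}\big).
\end{equation}
We also have
$$z^{*}(\xi)\leq Z(\xi):=K^{-\frac23}\sum_{\nu\in\{2,3,5\}}\sum_{l=1}^{K}b_{\nu}^{*}\big(\xi-L(l+5\nu K)\big).$$

We first choose $L$. Expanding the cube we get
$$f(z)=\sum_{l,\nu_{1},\nu_{2},\nu_{3}}d_{l}\,b_{\nu_{1}}\bar b_{\nu_{2}}b_{\nu_{3}}\,e^{iLjx},\qquad j=l+5K(\nu_{1}-\nu_{2}+\nu_{3}),$$
and in the same way
$$B(Z)=\sum_{l,\nu_{1},\nu_{2},\nu_{3}}d_{l}\int\jb{Lj+\xi_{1}-\xi_{2}+\xi_{3}}^{-2}\,b_{\nu_{1}}^{*}(\xi_{1})b_{\nu_{2}}^{*}(\xi_{2})b_{\nu_{3}}^{*}(\xi_{3})\,d\xi_{1}d\xi_{2}d\xi_{3}.$$
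Each integer $j$ occurs at most $27$ times. The value $j=0$ occurs only for $l=0$ and $(\nu_{1},\nu_{2},\nu_{3})=(2,5,3)$ or $(3,5,2)$. These two terms contribute $2d_{0}\zeta^{2}b_{3}=-F$ to $f(z)$. By the inequality $\jb{\xi+\xi'}^{-2}\lesssim\jb{\xi}^{-2}\jb{\xi'}^{2}$ and the choice of $\zeta$, they contribute at most $C_{0}[F]$ to $B(Z)$. By the same inequality each remaining term is $O(\jb{Lj}^{-2})$. Hence
$$[F+f(z)]\leq C_{F}L^{-2},\qquad B(Z)\leq C_{0}[F]+C_{F}L^{-2},$$
with $C_{F}$ independent of $K$ and $L$. We fix $L$ such that $C_{F}L^{-2}\leq\epsilon/2$.

Now we let $K\to\infty$. The function $K^{2/3}Z$ is a sum of $3K$ translates of uniformly rapidly decreasing functions, centred at distinct integers of size $O(K)$. Therefore $\|\jb{\xi}^{s}Z\|_{2}\lesssim K^{s-1/6}\to0$. The supports of $z$ and $w$ lie in a fixed compact set, on which $D$ has $L^{2}$ norm $O(K^{-1/6})$. Thus $z$, $z_{t}$ and $w_{t}$ tend to zero in $L^{2}(\M)$ uniformly in $t$, and $\|r^{*}\|_{1}+\|\jb{\xi}^{s}r^{*}\|_{2}\to0$. It follows that $\|\jb{\xi}^{s}w^{*}\|_{2}\to0$ and that
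$$[\partial_{x}^{-1}w_{t}-iw_{x}]\lesssim\sup_{t}\|\partial_{x}^{-1}w_{t}\|_{1}+\|w^{*}\|_{2}\to0.$$
The middle bracket of (\ref{Ftilde}) consists of cubic terms which contain at least one factor $u$ or $r$, and at least one factor $z$ or $r$. We apply (\ref{B}) with the $L^{1}$ norm on a factor $u^{*}$ or $r^{*}$ and see that these terms tend to zero in $[\,\cdot\,]$. For the same reason
$$B(h+w^{*})\leq B(h+Z+r^{*})=B(h)+B(Z)+o(1).$$
So all three claims hold for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Take $g\in\mathcal D$ with $g_{x}\neq0$ and start from the approximate solution
$$u^{(0)}=g_{x},\qquad F^{(0)}=g_{t}-ig_{xx}+f(g_{x}),$$
with $h^{(0)}=(u^{(0)})^{*}$. We apply Lemma \ref{step} repeatedly, with $\epsilon_{n}=2^{-n}\epsilon_{0}$ and exponents $s_{n}$ increasing to $\frac16$. This produces approximate solutions $(u^{(n)},F^{(n)})$ with $u^{(n)}=u^{(n-1)}+w^{(n)}$, and we set $h^{(n)}=h^{(n-1)}+(w^{(n)})^{*}$.

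The sequence $u^{(n)}$ converges in $C([0,T],H^{s})$ for every $s<\frac16$. Its limit $u$ satisfies $u(0)=0$, and $u\neq0$ if $\epsilon_{0}$ is small. The functions $h^{(n)}$ increase to some $h\in L^{2}$, and by monotone convergence
$$B(h)\leq B(h^{(0)})+C_{0}[F^{(0)}]+(C_{0}+1)\epsilon_{0}<\infty.$$
For every $t$ the Fourier transforms of $u^{(n)}(t)$ are bounded by $h$ and converge almost everywhere to $\hat u(t)$. For a test function $\phi$ on $(0,T)\times\M$ define
$$\langle\mathfrak f,\phi\rangle=(2\pi)^{-3}\int_{0}^{T}\int\hat u(t,\xi_{1})\overline{\hat u(t,\xi_{2})}\hat u(t,\xi_{3})\,\hat\phi(t,-\xi_{1}+\xi_{2}-\xi_{3})\,d\xi_{1}d\xi_{2}d\xi_{3}\,dt.$$
The integral converges absolutely because $B(h)<\infty$. By dominated convergence $f(u^{(n)})\to\mathfrak f$, and also $f(T_{N}u)\to\mathfrak f$ for every sequence of Fourier cutoffs. Since $[F^{(n)}]\to0$, we can pass to the limit in the equation for $u^{(n)}$ and obtain $u_{t}=iu_{xx}-\mathfrak f_{x}$.
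\end{proof}

\end{document}
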